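\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hiw}{H^1_{\mathrm{Iw}}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\codim}{codim}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

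\begin{document}
\title[Poles of Coleman maps and Mazur's conjecture]{Poles of signed Coleman maps and Mazur's conjecture over tamely ramified base fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and $p$ an odd prime of good reduction with $a_p=0$. Over a tamely ramified non-abelian extension of $\Q_p$, the signed Coleman maps of $E$ are a priori defined only near the boundary of weight space. We show that, suitably normalised, they continue to the complement of $\Z_p$ with infinitely many simple poles at fractional weights. We compute the residues and deduce that the algebraic relations between these maps are stable under a product of special linear groups. For $E$ without complex multiplication, this yields Mazur's conjecture on Mordell--Weil groups in cyclotomic towers for every Artin twist that is tame at $p$ and has a non-abelian local constituent of small multiplicity relative to its dimension.
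\end{abstract}

\maketitle

\section{Introduction}
Mazur \cite{Maz} conjectured that an elliptic curve has a finitely generated group of points over the cyclotomic $\Z_p$-extension of any number field $K$. For $E/\Q$ and $K/\Q$ abelian, this is a theorem of Kato and Rohrlich \cite[Theorem~14.4]{Kato}. At supersingular primes with $a_p=0$, the standard approach goes through Kobayashi's plus/minus Selmer groups \cite{Kob}: the rank is bounded as soon as both are cotorsion. The underlying local theory was extended to fields in which $p$ splits completely by Iovita--Pollack \cite{IP}, and to fields in which $p$ is unramified by B.~D.~Kim \cite{Kim07}.

Forr\'as and M\"uller \cite{FM} took up the case of ramified base fields, aiming at a Kida formula under a cotorsion hypothesis. They point out that Kobayashi's norm coherent points, and with them his Coleman maps, are not available there. The purpose of this paper is to determine what the Coleman maps become under tame ramification, and to use the answer to prove new cases of Mazur's conjecture. When the local extension is non-abelian, the maps turn out to be highly transcendental over the Iwasawa algebra, and this transcendence can take the place of a cotorsion hypothesis.

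We need some notation. Let $p$ be an odd prime, fix $\Qbar\subset\Qbar_p$, and write $G_p\subset G_\Q$ for the resulting decomposition group. Let $\eta$ be the unramified quadratic character of $G_p$. Throughout, $E/\Q$ is an elliptic curve with good reduction at $p$ and $a_p=0$; for $p\ge5$ this just means that $p$ is supersingular. Put $V=T_pE\otimes\Q_p$. Let $\Lambda=\Z_p[[X]]$ be the Iwasawa algebra of the cyclotomic $\Z_p$-extension, and let $\cR$ be the Robba ring in the variable $X$. For $y\in\Z_p$, the point $X_y=(1+p)^y-1$ of the open unit disc is the character of weight $y$.

Let $W$ be a tame representation of $G_p$ with finite image, on which inertia acts through a group of order dividing $e$, where $p\nmid e$. To $V\otimes W$ we attach a vector space $N=\bigoplus_sN_s$ of dimension $2\dim W$, graded by $s\in\frac1e\Z/(p-1)\Z$, together with a Frobenius $\Phi\colon N_s\xrightarrow{\sim}N_{ps}$. The constituents of $W$ of dimension at least $2$ account for the non-integral classes $s$. We construct a $\Lambda$-linear map
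\[\Col=(\Col_s)_s\colon\Hiw(\Q_p,V\otimes W)\longrightarrow\cR\otimes N .\]
After rescaling, its components cut out the Bloch--Kato subgroups at the characters of large even, resp.\ odd, conductor exponent, just as Kobayashi's maps do (\S\ref{sec:signed}). The first main result describes $\Col$ in the interior of the disc.

\begin{thm*}[Poles of Coleman maps, Theorems~\ref{thm:poles} and~\ref{thm:relations}]\leavevmode
\begin{enumerate}
\item For every class $z$ one has
\[\Col(z)=G_0+\sum_{y\in\frac1e\Z}\frac{c_y(z)}{X-X_y},\]
where $G_0$ is analytic on the open unit disc and $c_y(z)$ decays exponentially as $y\to\pm\infty$.
\item Let $s$ be non-integral. For infinitely many $y\in s$ there is a constant $\varepsilon_y\ne0$ such that $c_y(z)=\varepsilon_y\,\Phi\Col_s(z)(X_y)$ for all $z$.
\item The ideal of polynomial relations between $\Col(z_1),\dots,\Col(z_n)$, with coefficients analytic on the disc, is stable under a product of groups $\mathrm{SL}_h$. There is one factor for each orbit $\{s,ps,\dots\}$ of length $h\ge2$ and each eigenvalue of $\Phi^h$ on $N_s$.
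\end{enumerate}
\end{thm*}

We turn to the global result. For a positive integer $h$, put $h^*=h$ if $h$ is odd and $h^*=h/2$ if $h$ is even. Consider the following conditions on an irreducible Artin representation $\rho$ of $G_\Q$:
\begin{itemize}
\item[(H1)] $\rho$ is tamely ramified at $p$;
\item[(H2)] $\rho|_{G_p}$ has an irreducible constituent $\tau$ of dimension $h\ge2$ such that the number $m$ of constituents isomorphic to $\tau$ or to $\tau\otimes\eta$ satisfies $m=1$ or $2m<h^*$.
\end{itemize}

\begin{thm*}[Mazur's conjecture for Artin twists, Theorem~\ref{thm:mazur}]
Suppose that $E$ has no complex multiplication and that $\rho$ satisfies \textup{(H1)} and \textup{(H2)}. Then $\rho\otimes\chi$ occurs in $E(\Qbar)\otimes\Qbar$ for only finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{thm*}

The conditions on $\rho$ involve only its restriction to $G_p$. No automorphy, non-vanishing of $L$-values or vanishing of $\mu$-invariants is assumed. For instance, the theorem covers every $\rho$ of dimension $2$ or $3$ that is tame at $p$ with $\rho(G_p)$ non-abelian, including even icosahedral representations.

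\begin{cor*}[Corollary~\ref{cor:fields}]
Suppose that $E$ has no complex multiplication. Let $K$ be a number field in which $p$ is tamely ramified, with ramification indices $e_v$ and residue degrees $f_v$ for $v\mid p$. Then $E(K(\mu_{p^\infty}))$ is finitely generated in each of the following cases.
\begin{itemize}
\item[(a)] $K/\Q$ is Galois and has a single prime above $p$.
\item[(b)] $p$ is totally ramified in $K$, and $\gcd([K:\Q],p-1)\le2$.
\item[(c)] $G_\Q$ acts doubly transitively on the embeddings of $K$, and there is an integer $q$, modulo which $p$ has multiplicative order $h\ge2$, such that $f=\sum_{q\mid e_v}f_v$ satisfies $f=1$ or $0<2f<h^*$.
\end{itemize}
\end{cor*}

The residue formula rests on two observations. A tame $(\varphi,\Gamma)$-module makes sense on an annulus lying inside the circle of the $p$-th roots of unity, and $\Gamma$ acts diagonally there. Moreover, each graded piece has rank one, which gives a quadratic identity between Iwasawa pairings. The residues are nilpotent operators, and they act on algebraic relations in the way local monodromy does in Schlesinger's density theorem. Since global cohomology is defined over $\Lambda$, this forces the local components of Selmer classes in high layers to have small rank (Theorem~\ref{thm:orth}). Transcendence theory shows that logarithms of global points cannot have such small rank.

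We comment on related work. Over non-abelian fields, the published results on Mazur's conjecture that we know of require a global input. This may be the vanishing of a $\mu$-invariant, as in the Kida formula of Hachimori--Matsuno \cite{HM}, or the non-vanishing of an $L$-value, as in the work of Kings--Loeffler--Zerbes \cite{KLZ}. Conditional rank bounds at non-ordinary primes are due to B.~D.~Kim \cite{Kim18}, who allows ramification, and to Lei--Ponsinet \cite{LP}. Nakamura \cite{Nak} extended Perrin-Riou's exponential to de Rham representations. The closest precursor of our local results is the work of Rodrigues Jacinto \cite{RJ}, who obtains analytic functions on an open set containing the characters of large conductor. Forr\'as--Lei \cite{FL} study a signed theory over certain tame extensions for curves with complex multiplication. Series of simple fractions and their quasi-analyticity go back to Borel, Wolff, Denjoy and Gonchar in the complex setting (see \cite{RS}), and residue conditions as in (2) are known as discrete Riemann--Hilbert problems \cite{Bor}. The rank estimate of \S\ref{sec:logs} is due to Waldschmidt.

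Our method does not prove Mazur's conjecture in general. It says nothing when $\rho(G_p)$ is abelian, it does not treat wild ramification, and it bounds Mordell--Weil ranks but not Selmer coranks. We do not use the results of \cite{FM}; see Remark~\ref{rem:FM} for a comparison.

Section~\ref{sec:prelim} contains a uniqueness theorem for series of simple fractions and recalls facts on $(\varphi,\Gamma)$-modules. The Coleman maps are constructed and studied in Section~\ref{sec:local}, and they are applied to Selmer groups in Section~\ref{sec:global}. Section~\ref{sec:logs} deals with elliptic logarithms, and Section~\ref{sec:mazur} completes the proof of the global results.

\section{Preliminaries}\label{sec:prelim}
Let $L/\Q_p$ be a finite extension, which we enlarge when convenient, and normalise $|p|=1/p$. Let $\cR$ be the Robba ring over $L$ in the variable $X$. Let $\cR^+$ be its subring of functions analytic on the open unit disc, and $\cR^b$ its subfield of bounded elements. The same rings in a second variable $\pi$ are denoted by $R$, $R^+$ and $R^b$.

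\subsection{Series of simple fractions}
Fix an integer $e\ge1$ prime to $p$, and put $\cY=\frac1e\Z\subset\Z_p$. Writing $|\cdot|_\infty$ for the real absolute value, we have
\begin{equation}\label{eq:sep}
|X_y-X_{y'}|=|p(y-y')|\ge(pe|y-y'|_\infty)^{-1}\qquad\text{for $y\neq y'$ in $\cY$}.
\end{equation}
Let $\Omega$ be the complement of $p\Z_p=\{X_y:y\in\Z_p\}$ in the open unit disc. It is an increasing union of closed discs with finitely many holes. Hence $\mathcal O(\Omega)$ is a domain, and it injects into $\cR$ and into the ring of functions on any nonempty affinoid subdomain.

\begin{defn}
A \emph{simple series} is a function on $\Omega$ of the form
\[G=G_0+\sum_{y\in\cY}\frac{c_y}{X-X_y},\]
with $G_0\in\cR^+$, $c_y\in L$ and $|c_y|=O(p^{-c|y|_\infty})$ for some $c>0$. Let $\cA\subset\mathcal O(\Omega)$ be the $L$-algebra generated by the simple series.
\end{defn}

\begin{lemma}\label{lem:laurent}
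For each $y\in\cY$, termwise expansion of simple series extends to a ring homomorphism $\cA\to L((X-X_y))$.
\end{lemma}
\begin{proof}
The sums defining the coefficients converge by \eqref{eq:sep}. Let $\vartheta\in\Qbar_p$ be a unit whose residue is not in $\mathbb F_p$, and put $X=X_y+p^n\vartheta$. Then $|X-X_{y'}|\ge|X_y-X_{y'}|$ for all $y'$. For $y'\ne y$, the remainder after $k$ terms in the expansion of $c_{y'}/(X-X_{y'})$ is therefore at most $p^{-nk}|c_{y'}||X_y-X_{y'}|^{-k-1}$. This is $O(p^{-nk})$ uniformly in $y'$. So the termwise expansion is the asymptotic expansion of $G(X_y+p^n\vartheta)$ as $n\to\infty$. Asymptotic expansions are unique and respect sums and products.
\end{proof}

Poles, residues and values at $X_y$ will always refer to this expansion. The next statement is a $p$-adic version of Gonchar's quasi-analyticity.

\begin{prop}\label{prop:unique}
Let $G\in\cA$ and $y_0\in\cY$. If the constant term of $G$ at $X_y$ vanishes for all sufficiently large $y\in y_0+(p-1)\Z$, then $G=0$.
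\end{prop}
\begin{proof}
Write $G$ as a polynomial of degree $D$ in finitely many simple series with a common decay rate $c$. Let $G_K$ be obtained by omitting from these series all terms with $|y|_\infty>K$. It is meromorphic on the disc, with poles of order at most $D$ at the points $X_y$ with $|y|_\infty\le K$.

Suppose that $K<y=O(K)$. By \eqref{eq:sep}, the Laurent coefficients of order at most $D$ at $X_y$ are $O(K^{D+1})$ for each of the simple series, and $O(K^{D+1}p^{-cK})$ for the omitted parts. If moreover $y\in y_0+(p-1)\Z$, the hypothesis gives
\begin{equation}\label{eq:small}
|G_K(X_y)|\le K^{O(1)}p^{-cK}.
\end{equation}

Assume that $G\ne0$, and fix $n$ with $2eD/p^n<c$. Put $\xi=(X-X_{y_0})/p^{n+1}$. On the disc $|\xi|\le1$, write $G_K=v_KP_K(\xi)/Q_K(\xi)$, where $v_K$ is a unit and $P_K,Q_K$ are coprime monic polynomials with roots in the disc. On the complement of the $p$ residue discs that meet $p\Z_p$, the functions $G_K$ converge uniformly to $G\ne0$. So for large $K$ and $K'$, the quotient $G_K/G_{K'}$ has Gauss norm $1$ and reduction $1$. Hence $|v_K|$ and $\deg P_K-\deg Q_K$ are eventually constant. The disc contains $X_y$ only if $y\equiv y_0\pmod{p^n}$, and therefore
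\[k:=\deg P_K\le 2eDK/p^n+O(1).\]

Let $y^{(0)},\dots,y^{(k)}$ be the smallest elements of $y_0+(p-1)p^n\Z$ exceeding $K$. They are $O(K)$, and their $\xi$-coordinates satisfy $|\xi_i-\xi_j|=|i-j|$. By Lagrange interpolation, $1=\sum_iP_K(\xi_i)/\prod_{j\ne i}(\xi_i-\xi_j)$. Thus $|P_K(\xi_i)|\ge|i!\,(k-i)!|\ge p^{-k}$ for some $i$. At this point $|G_K|\ge|v_K|p^{-k}$, which contradicts \eqref{eq:small} for large $K$.
\end{proof}

\subsection{\texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules}
Let $\Gamma=\{\sigma_a:a\in\Z_p^\times\}$, with torsion subgroup $\Delta$, and write $a=\omega(a)\langle a\rangle$, where $\omega$ is the Teichm\"uller character. As usual, $\sigma_a\pi=(1+\pi)^a-1$, $\varphi\pi=(1+\pi)^p-1$ and $t=\log(1+\pi)$, and $\psi$ is the standard left inverse of $\varphi$. We identify $X$ with $\sigma_{1+p}-1$. The Iwasawa cohomology $\Hiw$ is taken along the cyclotomic $\Z_p$-extension.

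We use the following facts from \cite[II.1, III.3]{CC}, \cite[\S V.1]{Col} and \cite[Theorem~3.1.1, \S\S4.3--4.4]{KPX}.

\begin{prop}\label{prop:recall}
Let $D$ be an \'etale $(\varphi,\Gamma)$-module of rank $d$ over $R^b$.
\begin{enumerate}
\item The operator $X$ is invertible on $D^{\psi=0}$ and on $(R\otimes D)^{\psi=0}$, and over every sufficiently thin annulus the action of $L[X^{\pm1}]$ extends by continuity to Laurent series converging on a corresponding annulus in $X$. This makes $D^{\psi=0,\Delta}$ free of rank $d$ over $\cR^b$, and $(R\otimes D)^{\psi=0,\Delta}$ free of rank $d$ over $\cR$.
\item If $D=D^\dagger(U)$, then $\Hiw(\Q_p,U)=D^{\psi=1,\Delta}$, and $1-\varphi$ induces an isomorphism $\cR^b\otimes_{\Lambda\otimes L}\Hiw(\Q_p,U)\cong D^{\psi=0,\Delta}$.
\end{enumerate}
\end{prop}

Until Section~\ref{sec:mazur}, $\chi$ denotes a character of finite order of $\Gamma/\Delta$. Evaluation at $\chi$ means evaluation at $X=\chi(\sigma_{1+p})^{-1}-1$, and ``almost all'' means all but finitely many. A nonzero element of $\cR^b$ is defined and nonzero at almost all $\chi$.

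\section{Local considerations}\label{sec:local}

\subsection{Tame \texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules}\label{sec:tame}
Let $S=\cY/(p-1)\Z$. Multiplication by $p$ permutes $S$, and $ps=s$ if and only if the class $s$ consists of integers. Let $\bigoplus_{s\in S}R_s$ be the graded $R$-algebra spanned by symbols $[y]$ for $y\in\cY$, with $[y][y']=[y+y']$, $[0]=1$ and $[p-1]=\pi^{p-1}$. Thus $R_s=R\,[y]$ is free of rank one for any $y\in s$. Put
\begin{equation}\label{eq:action}
\sigma_a[y]=\Big(\frac{\sigma_a\pi}{\omega(a)\pi}\Big)^y[y],\qquad\varphi[y]=\Big(\frac{\varphi\pi}{\pi^p}\Big)^y[py],
\end{equation}
where the powers are given by the binomial series. Define $R_s^b\subset R_s$ in the same way. Then $\bigoplus_sR^b_s$ is an \'etale $(\varphi,\Gamma)$-module, and $\psi$ maps $R_{ps}$ to $R_s$.

We have $R_{ps}^{\psi=0}=\bigoplus_{a\in\mu_{p-1}}(1+\pi)^a\varphi(R_s)$, and $\Delta$ permutes these summands freely. So every $R_s^{\psi=0,\Delta}$ is nonzero. By Proposition~\ref{prop:recall}, each of them is a torsion-free $\cR$-module of rank one.

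A \emph{graded $\varphi$-module} is a finite-dimensional $L$-vector space $M=\bigoplus_{s\in S}M_s$ with isomorphisms $\Phi\colon M_s\to M_{ps}$. It gives rise to the $(\varphi,\Gamma)$-module $R(M)=\bigoplus_sR_s\otimes M_s$, whose Frobenius is $\varphi\otimes\Phi$.

\begin{lemma}\label{lem:tame}
Let $W$ be an $L$-linear representation of $G_p$ with finite image, on which inertia acts through a group of order dividing $e$. There is a graded $\varphi$-module $M(W)$, functorial in $W$, with $D^\dagger(W)=\bigoplus_sR_s^b\otimes M_s(W)$.

If $W$ is absolutely irreducible of dimension $h$, then $M(W)$ consists of $h$ lines, indexed by an orbit $\{s,ps,\dots,p^{h-1}s\}$. After enlarging $L$, the representation $W$ is determined by this orbit and the scalar $\Phi^h$. Twisting by $\eta$ replaces $\Phi$ by $-\Phi$.
\end{lemma}
\begin{proof}
Fontaine's field $\mathbf B^\dagger$ contains $\Q_p^{\mathrm{ur}}$ and a root $\pi^{1/e}$. For $g\in G_p$, write
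\[g(\pi^{1/e})=\theta(g)\Big(\frac{g\pi}{\omega(g)\pi}\Big)^{1/e}\pi^{1/e}.\]
Then $\theta$ is a cocycle with values in $\mu_{e(p-1)}\subset\Q_p^{\mathrm{ur}}$, and $\theta^e=\omega$. On the inertia group of $\Q_p(\mu_{p^\infty})$ it is a character of order $e$. So on that of $\Q_p$ it is a character of order $e(p-1)$. For $y\in s$, put
\[M_s(W)=\{w\in\Q_p^{\mathrm{ur}}\otimes_{\Q_p}W:g(w)=\theta(g)^{-ey}w\text{ for all }g\in G_p\}.\]
By Hilbert 90, $\Q_p^{\mathrm{ur}}\otimes M_s(W)$ is the $\theta^{-ey}$-eigenspace of inertia, and these eigenspaces exhaust $\Q_p^{\mathrm{ur}}\otimes W$. The Frobenius of $\Q_p^{\mathrm{ur}}$ induces $\Phi$. The map $[y]\otimes w\mapsto\pi^yw$ is compatible with \eqref{eq:action} and is the required isomorphism.

An absolutely irreducible tame representation of dimension $h$ is induced from a character of the unramified extension of degree $h$. Its inertia characters are distinct and form a single Frobenius orbit. It is determined by them and by the $h$-th power of Frobenius. This gives the remaining assertions.
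\end{proof}

\subsection{Continuation of the Iwasawa pairing}
Let $r=p^{-1/(p-1)}$. Let $R^\circ\subset R$ be the ring of analytic functions on $r^p<|\pi|<1$, and put $R_s^\circ=R^\circ[y]$ for $y\in s$. The function $\varphi\pi/\pi^p$ takes values in the principal units on $|\pi|>r$. For $r'\ge r$, the map $\varphi$ is a $\mu_p$-covering from $r'<|\pi|<1$ onto $r'^p<|\pi|<1$. Hence $\psi$ takes sections over the first annulus to sections over the second. It follows that $\psi(R^\circ_{ps})\subset R^\circ_s$ and, by iteration, that
\begin{equation}\label{eq:overconv}
R(M)^{\psi=1}\subset\bigoplus_sR_s^\circ\otimes M_s .
\end{equation}

On the disc $|\pi|<r$, the function $t$ is a coordinate and $|t/\pi-1|<1$. Over the inner annulus $A=\{r^p<|\pi|<r\}$ we may therefore put $T^y=(t/\pi)^y[y]$. By \eqref{eq:action},
\[\sigma_aT^y=\langle a\rangle^yT^y,\qquad T^{y+p-1}=t^{p-1}T^y .\]
Consequently every $\Delta$-invariant $f\in R_s^\circ$ has an expansion $f=\sum_{y\in s}a_y(f)T^y$ on $A$. For $g\in R^\circ_{-s}$ and $y\in s$, put $b_y(g)=\res(T^yg\,dt)$. For $y\notin s$, set $a_y(f)=b_y(g)=0$.

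For $f\in R_s$ and $g\in R_{-s}$, put $\{f,g\}=\res(fg\,dt)$. The operators $\varphi$ and $\psi$ are adjoint for this pairing. Since $\cR$ is its own continuous dual under the residue pairing, for $\Delta$-invariant $f$ there is a unique $\langle f,g\rangle\in\cR$ with
\[\res\Big(\lambda\cdot\langle f,g\rangle\,\frac{dX}{1+X}\Big)=\{\lambda\cdot(1-\varphi\psi)f,\;g\}\qquad\text{for all }\lambda\in\cR .\]
This is the usual Iwasawa pairing. For fixed $g$, it is an $\cR$-linear function of $(1-\varphi\psi)f\in R_s^{\psi=0,\Delta}$. As this module has rank one,
\begin{equation}\label{eq:rankone}
\langle f,g\rangle\langle f',g'\rangle=\langle f',g\rangle\langle f,g'\rangle .
\end{equation}

\begin{prop}\label{prop:pairing}
Let $f\in R_s^\circ$ be $\Delta$-invariant and let $g\in R^\circ_{-s}$. Then $\langle f,g\rangle$ is a simple series, and its residue at $X_y$ is
\[(1+X_y)\big(a_y(f)b_y(g)-a_y(\psi f)b_y(\psi g)\big).\]
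\end{prop}
\begin{proof}
For every $r'\in(r^p,r)$ we have $|a_y(f)|=O(r'^{-y})$ and $|b_y(g)|=O(r'^y)$. Using different radii in the two estimates, we see that $a_y(f)b_y(g)$ decays exponentially as $y\to\pm\infty$. The same holds for $\psi f$ and $\psi g$. Put $d_y=a_y(f)b_y(g)-a_y(\psi f)b_y(\psi g)$. Computing residues on $A$, we find for $n\ge0$ that
\[\{\sigma_{1+p}^n(1-\varphi\psi)f,g\}=\{\sigma_{1+p}^nf,g\}-\{\sigma_{1+p}^n\psi f,\psi g\}=\sum_yd_y(1+X_y)^n .\]
So $\langle f,g\rangle$ and $\sum_yd_y(1+X_y)/(X-X_y)$ have the same residue against $(1+X)^{n-1}dX$ for all $n\ge0$. Their difference therefore lies in $\cR^+$.
\end{proof}

\subsection{Computation of the residues}
We first choose suitable test elements $g$.

\begin{lemma}\label{lem:test}
There are elements $g_s\in R^\circ_{-s}$ and $\Delta$-invariant elements $f_s\in R_s^\circ$, for $s\in S$, with the following properties.
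\begin{enumerate}
\item $\beta_s:=\langle f_s,g_s\rangle\ne0$.
\item $b_y(g_s)=0$ for all sufficiently large $y$.
\item $b_y(\psi g_{ps})\ne0$ for all $y\in s$, if $s$ is non-integral.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct $f_{ps}$ and $g_{ps}$. As Laurent polynomials are dense in $R$, we can choose $f_{ps}$ with $(1-\varphi\psi)f_{ps}\neq0$. For sufficiently negative $y_1\in-ps$, the functional $g\mapsto\{(1-\varphi\psi)f_{ps},g\}$ is nonzero on the Fr\'echet space $R^+[y_1]$. Every $g$ in this space satisfies $b_y(g)=0$ for $y\ge-y_1$, because $T^yg$ is then analytic on $|\pi|<r$. By Baire's theorem, it remains to show that for each non-integral $y\in s$ the continuous functional $g\mapsto b_y(\psi g)$ is nonzero on $R^+[y_1]$.

By adjunction, $b_y(\psi g)=\res(\varphi(T^y)g\,dt)$, where the residue is taken on $\varphi^{-1}(A)=\{r<|\pi|<r^{1/p}\}$. If this vanishes for all $g$, then the function $F=\varphi(T^y)[y_1]$ has no polar part, so it extends to the disc $|\pi|<r^{1/p}$. With $\nu=e(p-1)$ we have
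\[F^\nu=(pt)^{\nu y}\pi^{\nu y_1}.\]
Since $t$ has a simple zero at $\zeta_p-1$, the order of $F$ at that point equals $y$. This is impossible, as $y\notin\Z$.
\end{proof}

Fix such elements. For a graded $\varphi$-module $M$ and $z=\sum_sz_s\in R(M)^{\psi=1,\Delta}$, define
\[\Col_s(z)=\langle z_s,g_s\rangle\in\cR\otimes M_s,\qquad\Col(z)=\sum_s\Col_s(z).\]
Let $\pr_s$ be the projection onto $M_s$, and put $\mathsf n_s=\Phi\circ\pr_s$. If $s$ is non-integral, then $\mathsf n_s^2=0$.

\begin{thm}\label{thm:poles}
The coordinates of $\Col(z)$ are simple series. Let $s$ be non-integral and let $y\in s$ be sufficiently large. Then $\beta_s$ and $\Col_s(z)$ are regular at $X_y$. If $\beta_s(X_y)\ne0$, there is a constant $\varepsilon_y\in L^\times$, independent of $M$ and $z$, such that
\[\res_{X=X_y}\Col(z)=\varepsilon_y\cdot\big(\mathsf n_s\Col(z)\big)(X_y).\]
The condition $\beta_s(X_y)\neq0$ holds for arbitrarily large $y\in s$.
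\end{thm}
\begin{proof}
The first assertion follows from \eqref{eq:overconv} and Proposition~\ref{prop:pairing}. Let $y\in s$ be so large that $b_y(g_{s'})=0$ for all $s'\in S$, and let $f\in R_s^\circ$ be $\Delta$-invariant. Since $s/p\ne s$, we have $a_y(\psi f)=0$. Hence $\langle f,g_s\rangle$ is regular at $X_y$. The last assertion now follows from Proposition~\ref{prop:unique}.

The element $g'=\pi^{-1}[-y]$ satisfies $b_y(g')=1$, so $\langle f,g'\rangle$ has residue $(1+X_y)a_y(f)$ at $X_y$. Taking residues in \eqref{eq:rankone}, with $f'=f_s$ and $g=g_s$, gives
\[a_y(f_s)\cdot\langle f,g_s\rangle(X_y)=\beta_s(X_y)\cdot a_y(f).\]
The functional $a_y$ takes the value $1$ on the $\Delta$-average of $[y]$. So if $\beta_s(X_y)\ne0$, there is a constant $\kappa_y\ne0$ such that
\begin{equation}\label{eq:value}
a_y(f)=\kappa_y\cdot\langle f,g_s\rangle(X_y)\qquad\text{for all }f.
\end{equation}

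By Proposition~\ref{prop:pairing}, the only component of $\Col(z)$ that can have a pole at $X_y$ is $\Col_{ps}(z)$. The equation $\psi z=z$ says that $(\psi\otimes1)z_{ps}=(1\otimes\Phi)z_s$. So the residue equals
\[-(1+X_y)\,b_y(\psi g_{ps})\,\Phi\,a_y(z_s).\]
By \eqref{eq:value} and Lemma~\ref{lem:test}(3), we may take $\varepsilon_y=-(1+X_y)\kappa_yb_y(\psi g_{ps})$.
\end{proof}

\subsection{Algebraic relations}
Let $O=\{s,ps,\dots,p^{h-1}s\}$ be an orbit of length $h\ge2$. Assume that $\Phi^h$ is diagonalisable over $L$ on $M_s$, for every such orbit. If $M_{s,\lambda}\subset M_s$ is an eigenspace, put
\[M_{O,\lambda}=\bigoplus_{i=0}^{h-1}\Phi^iM_{s,\lambda}=L^h\otimes M_{s,\lambda}.\]
The group $\mathcal G=\prod_{O,\lambda}\mathrm{SL}_{|O|}$ acts on $M$ through the first tensor factors, and trivially on the $M_s$ with $s$ integral. Let $\mathfrak g$ be its Lie algebra.

\begin{lemma}\label{lem:lie}
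The operators $\mathsf n_s$, for $s$ non-integral, generate $\mathfrak g$.
\end{lemma}
\begin{proof}
It suffices to treat one orbit. Let $E_{ij}$, for $0\le i,j<h$, be the elementary matrices. In $\prod_\lambda\mathfrak{sl}_h$, our operators are the constant tuples $(E_{i+1,i})_\lambda$ and the tuple $(\lambda E_{0,h-1})_\lambda$. The highest root vector $E_{0,h-1}$ generates $\mathfrak{sl}_h$ under the adjoint action of the $E_{i+1,i}$. So we obtain $(\lambda\xi)_\lambda$ for all $\xi\in\mathfrak{sl}_h$. Taking brackets, we obtain $(\lambda^k\xi)_\lambda$ for all $k\ge1$. As the $\lambda$ are distinct and nonzero, these tuples span the product.
\end{proof}

\begin{thm}\label{thm:relations}
Let $z_1,\dots,z_n\in R(M)^{\psi=1,\Delta}$, and put $Y=(\Col(z_1),\dots,\Col(z_n))$. Let $I$ be the ideal of polynomial functions $F$ on $M^n$, with coefficients in $\cR^+$, such that $F(Y)=0$. Then $I$ is stable under $\mathfrak g$ and under $\mathcal G$.
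\end{thm}
\begin{proof}
The group $\mathcal G$ is generated by exponentials of nilpotent elements of $\mathfrak g$. By Lemma~\ref{lem:lie}, it is thus enough to show that $I$ is stable under the derivation $\partial$ attached to $\mathsf n=\mathsf n_s$, for $s$ non-integral. It satisfies
\begin{equation}\label{eq:taylor}
F((1+w\mathsf n)Z)=\sum_{i\ge0}\frac{w^i}{i!}\,(\partial^iF)(Z).
\end{equation}
Let $F\in I$ have degree $D$, and suppose that $\partial F\notin I$. Let $k\ge1$ be maximal with $G:=(\partial^kF)(Y)\ne0$. Then $G\in\cA$.

Let $y\in s$ be large with $\beta_s(X_y)\ne0$. In $L((X-X_y))$, put $w=\varepsilon_y/(X-X_y)$ and $Z=(1-w\mathsf n)Y$. By Theorem~\ref{thm:poles}, $Z$ is regular at $X_y$. By \eqref{eq:taylor} and the maximality of $k$, we have $(\partial^kF)(Z)=G$ and $(\partial^iF)(Z)=0$ for $i>k$. Therefore
\[0=F(Y)=\frac{w^k}{k!}\,G+\sum_{i<k}\frac{w^i}{i!}\,(\partial^iF)(Z).\]
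Here $w$ has a simple pole and all $(\partial^iF)(Z)$ are regular. Hence $G$ is regular at $X_y$ and vanishes there.

At the remaining large $y\in s$, the function $\beta_s$ vanishes and $G$ has a pole of order at most $D$. Thus $\beta_s^{D+1}G$ vanishes at $X_y$ for all large $y\in s$. By Proposition~\ref{prop:unique} it is zero. This is a contradiction, since $\cA$ is a domain.
\end{proof}

\subsection{Signed Coleman maps}\label{sec:signed}
We extend the scalars of $V$ to $L$. The space $D_{\mathrm{cris}}(V)$ has a basis $v^+,v^-$ with
\[\mathrm{Fil}^0=Lv^+,\qquad\varphi v^+=v^-,\qquad\varphi v^-=-p^{-1}v^+.\]
As the Hodge--Tate weights of $V$ are $0$ and $1$, we have $D^\dagger(V)\subset R\otimes D_{\mathrm{cris}}(V)$ by \cite[\S3]{Ber}. The map $v^\pm\mapsto\pm v^\pm$ preserves the filtration and anticommutes with $\varphi$. So it comes from an isomorphism $j_V\colon V\to V\otimes\eta$, and in particular it preserves $D^\dagger(V)$. Hence
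\[D^\dagger(V)=D^+\oplus D^-,\qquad D^\pm=D^\dagger(V)\cap Rv^\pm,\]
where $D^\pm$ are $\Gamma$-stable lines over $R^b$ that are interchanged by $\varphi$.

Let $W$ be as in Lemma~\ref{lem:tame}, and put $U=V\otimes W$. Let $N=M(W)\otimes D_{\mathrm{cris}}(V)$, a graded $\varphi$-module. Write $N_s^\pm=M_s(W)\otimes v^\pm$ and $N^\pm=\bigoplus_sN_s^\pm$, so that $\Phi N_s^\pm=N_{ps}^\mp$. Then
\[D^\dagger(U)=\bigoplus_{s,\pm}(R_s^b\otimes D^\pm)\otimes M_s(W)\subset R(N),\]
and so $\Col$ is defined on $\Hiw(\Q_p,U)$. Theorems~\ref{thm:poles} and~\ref{thm:relations}, applied to $N$, give the first theorem of the introduction.

As in \S\ref{sec:tame}, each $(R_s^b\otimes D^\pm)^{\psi=0,\Delta}$ is a line over $\cR^b$. Fix a basis of each. By Proposition~\ref{prop:recall}, the coordinates of $(1-\varphi)z$ define an isomorphism
\[u=(u_s^\pm)_{s,\pm}\colon\cR^b\otimes\Hiw(\Q_p,U)\xrightarrow{\ \sim\ }\cR^b\otimes N .\]
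We call the $u_s^\pm$ the \emph{signed Coleman maps}, and write $u^\pm=(u_s^\pm)_s$. Pairing with $g_s$ is $\cR$-linear and injective on $R_s^{\psi=0,\Delta}$. Hence the components of $\Col$ satisfy
\begin{equation}\label{eq:rescale}
\Col_s^\pm=\alpha_s^\pm\,u_s^\pm\qquad\text{for certain nonzero }\alpha_s^\pm\in\cR .
\end{equation}

\begin{lemma}\label{lem:special}
For almost all $\chi$, evaluating $u$ at $\chi$ gives an isomorphism $H^1(\Q_p,U(\chi))\cong L(\chi)\otimes N$. If $\chi$ has conductor $p^n$, it identifies $H^1_f(\Q_p,U(\chi))$ with $L(\chi)\otimes N^-$ for even $n$, and with $L(\chi)\otimes N^+$ for odd $n$.
\end{lemma}
\begin{proof}
Iwasawa cohomology is finitely generated, so $H^1(\Q_p,U(\chi))$ is the fibre of $\Hiw(\Q_p,U)$ at $\chi$ for almost all $\chi$. This gives the first claim.

Let $n$ be large and, say, even. Consider the localisation map $\varphi^{-n}$ from the sections of $D^\dagger(U)$ over a fixed thin annulus to $\Q_p(\mu_{p^n})[[t]]\otimes D_{\mathrm{dR}}(U)$. Let $\epsilon_\chi$ be its composite with reduction modulo $t$ and projection to the $\chi^{-1}$-eigenspace. This map is continuous and $\Gamma$-equivariant. By the explicit reciprocity law \cite[Th\'eor\`eme~IV.2.1]{CC}, on $\Hiw(\Q_p,U)$ it is a nonzero multiple of the dual exponential at $\chi$.

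The map $\epsilon_\chi$ kills $\varphi z$, because $\varphi^{-n}(\varphi z)$ has coefficients in $\Q_p(\mu_{p^{n-1}})$. It also kills the summands involving $D^-$. Indeed, $\varphi^{-n}$ maps $D^-$ into $\Q_p(\mu_{p^n})[[t]]\otimes Lv^-$, while constant terms have to lie in $\mathrm{Fil}^0$. Expanding $(1-\varphi)z$ in the chosen bases, we see that $\epsilon_\chi(z)$ depends only on $u^+(z)(\chi)$. So $L(\chi)\otimes N^-$ lies in the kernel of the dual exponential, which is $H^1_g=H^1_f$. Both spaces have dimension $\dim W$.
\end{proof}

\begin{rem}\label{rem:FM}
Suppose that $W$ has no one-dimensional constituent over $\Qbar_p$, and that $z\in\Hiw(\Q_p,U)$ satisfies $u^+(z)=0$. Differentiating the relation $\Col^+(z)=0$ along each $\mathsf n_s$ gives $u^-(z)=0$, so $z$ is torsion. The same holds with the signs exchanged.

Now let $\cK/\Q_p$ be a tame Galois extension with maximal abelian subextension $\cK_0$. By the above and Lemma~\ref{lem:special}, the orthogonal complement of Kobayashi's subgroup $\widehat E^\pm(\cK_\infty)\otimes\Q_p/\Z_p$ has $\Lambda$-rank at most $[\cK_0:\Q_p]$. So the corank formula of \cite[\S3.1]{FM} cannot hold if $\cK\ne\cK_0$. (The sequence used in its proof fails to be exact by the finite group $\widehat E(\cK_n)/(\widehat E^+(\cK_n)+\widehat E^-(\cK_n))$.) This is why we work over $\cR^b$ and not with signed Selmer groups over $\Lambda$.
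\end{rem}

\section{Global considerations}\label{sec:global}
Let $W$ be an Artin representation of $G_\Q$ over $L$ that is tame at $p$. Put $U=V\otimes W$, so that $U^*(1)=V\otimes W^*$. Let $\tau$ be an absolutely irreducible constituent of $W|_{G_p}$ of dimension $h\ge2$, with orbit $O\subset S$. Let $m$ be the number of constituents isomorphic to $\tau$ or to $\tau\otimes\eta$, and let $W'$ be the sum of the other constituents.

\subsection{Blocks}
Using $j_V$ to identify $V\otimes\tau\otimes\eta$ with $V\otimes\tau$, we write
\[U|_{G_p}=\big((V\otimes\tau)\otimes Q\big)\oplus(V\otimes W'),\qquad\dim_LQ=m .\]
There is a corresponding decomposition $N=N_\tau\oplus N'$, compatible with $\Phi$, with $u$ and with $\Col$. Each piece $N_{\tau,s}^\pm$ with $s\in O$ is a line tensored with $Q$, and we identify it with $Q$. Then $\Phi$ acts between these pieces by nonzero scalars. By Lemma~\ref{lem:tame}, $N_\tau$ is a full eigenspace of $\Phi^{2h}$ on $\bigoplus_{s\in O}N_s$. Hence it is a sum of spaces $N_{O,\lambda}$.

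If $h$ is odd, we call $V\otimes\tau$ a \emph{block}. If $h$ is even, there is an isomorphism $j_\tau\colon\tau\to\tau\otimes\eta$. Up to a scalar, it acts by alternating signs on the inertia eigenlines, taken in the order in which Frobenius permutes them, and likewise on the lines $M_s(\tau)$. In this case the \emph{blocks} are the two eigenspaces of the automorphism $j_V\otimes j_\tau$ of $V\otimes\tau$. In both cases, $B\mapsto B^*(1)$ is a bijection onto the blocks of $V\otimes\tau^*$.

Under $u$, the summand $B\otimes Q$ corresponds to the sum of the $N^\pm_{\tau,s}$ with $s\in O^\pm(B)$. Here $O^\pm(B)=O$ if $h$ is odd. If $h$ is even, $O^+(B)$ and $O^-(B)$ are the two orbits of $p^2$ in $O$.

\begin{defn}
For $x\in H^1(\Q_p,U(\chi))$, let $\rk_B(x)$ be the rank of the component of $x$ in $H^1(\Q_p,B(\chi))\otimes Q$, regarded as a tensor. For a global class, we take the rank of its localisation at $p$.
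\end{defn}

\subsection{Ranks of Selmer classes}

\begin{thm}\label{thm:orth}
Assume that $h$ is even or that $m<h$. Let $B$ be a block. For almost all $\chi$, all classes $x\in H^1_f(\Q,U(\chi))$ and $x'\in H^1_f(\Q,U^*(1)(\chi^{-1}))$ satisfy
\[\rk_B(x)+\rk_{B^*(1)}(x')\le m .\]
\end{thm}
\begin{proof}
We treat the characters of conductor $p^n$ with $n$ even; for odd $n$, exchange the signs. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$, $\infty$ and the primes at which $U$ ramifies. Let $z_1,\dots,z_k$ be the localisations at $p$ of generators of the global Iwasawa cohomology $\Hiw(G_\Sigma,U)$. For almost all $\chi$, their specialisations span the image of $H^1(G_\Sigma,U(\chi))$ in $H^1(\Q_p,U(\chi))$.

Let $\mathcal L$ be the $\cR^b$-span of the $z_i$ in $\cR^b\otimes\Hiw(\Q_p,U)$. Let $\mathcal Z$ and $\mathcal I$ be the kernel and the image of $u^+\colon\mathcal L\to\cR^b\otimes N^+$. For $s\in O$, let $\iota_s\colon Q\to N^+$ be the inclusion of $N^+_{\tau,s}$.

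\emph{Step 1: differentiating the rank condition.} We use the argument of Flanders \cite{Fla}. Let $Y=(\Col(z_i))_i$, and let $\kappa$ be the rank of its $N^+$-component $Y^+$ over $\Frac\cR$. The minors of size $\kappa+1$ of $Y^+$ are polynomial relations for $Y$. By Theorem~\ref{thm:relations}, for each $\xi\in\mathfrak g$ the same minors of $Y^++w(\xi Y)^+$ vanish modulo $w^2$. In bases in which $Y^+$ is diagonal, this says that $(\xi Y)^+$ maps the kernel of $Y^+$ into the image of $Y^+$.

Let $s\in O^-(B)$ and $s'\in O^+(B)$ be distinct. We can write $s'=p^js$ with $j$ odd and $h\nmid j$. Let $\xi$ be equal to $\Phi^j\pr_s$ on $N_\tau$, and to zero on $N'$. On each $N_{O,\lambda}$ it is a multiple of an off-diagonal elementary matrix, so $\xi\in\mathfrak g$. It maps $N^-_{\tau,s}$ to $N^+_{\tau,s'}$ by a nonzero scalar. By \eqref{eq:rescale}, we obtain
\begin{equation}\label{eq:offdiag}
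\iota_{s'}u_s^-(z)\in\mathcal I\qquad\text{for all }z\in\mathcal Z,
\end{equation}
where $u_s^-(z)$ now denotes the component in $N^-_{\tau,s}=Q$. This holds first over $\Frac\cR$, and then over $\cR^b$, over which both sides are defined.

If $h$ is odd, we may also take $\xi=\Phi^h(\pr_s-\pr_{s'})$ on $N_\tau$. We obtain a nonzero $c\in\Frac\cR$, depending on $s$ and $s'$, with
\begin{equation}\label{eq:diag}
\iota_su_s^-(z)\equiv c\,\iota_{s'}u_{s'}^-(z)\pmod{\mathcal I}\qquad\text{for all }z\in\mathcal Z .
\end{equation}
If $c\notin\cR^b$, this forces $\iota_su_s^-(z)$ and $\iota_{s'}u_{s'}^-(z)$ to lie in $\mathcal I$ for all $z\in\mathcal Z$. So in any case we may take $c$ to be a nonzero element of $\cR^b$.

\emph{Step 2: specialisation.} For almost all $\chi$, the spaces $\mathcal L$, $\mathcal Z$ and $\mathcal I$ specialise to the image of global cohomology and to the kernel and the image of $u^+$ on it. Moreover, \eqref{eq:offdiag} and \eqref{eq:diag} remain valid at $\chi$, with $c(\chi)\ne0$. By Lemma~\ref{lem:special}, the localisation of $x$ lies in the specialisation of $\mathcal Z$. Put $q_s=u_s^-(x)\in L(\chi)\otimes Q$. Then $\rk_B(x)$ is the dimension of the span of the $q_s$ with $s\in O^-(B)$.

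Pairing with $x'$ gives a linear form on $H^1(\Q_p,U(\chi))$. It kills $H^1_f$, so it equals $\ell\circ u^+$ for a linear form $\ell$ on $L(\chi)\otimes N^+$. The local cohomology of $U(\chi)$ vanishes at all places other than $p$. So by global reciprocity, $\ell$ kills the specialisation of $\mathcal I$. Put $\ell_{s'}=\ell\circ\iota_{s'}$. By local duality, $\rk_{B^*(1)}(x')$ is the dimension of the span of the $\ell_{s'}$ with $s'\in O^+(B)$.

It remains to show that the matrix $C=(\ell_{s'}(q_s))$, indexed by $O^+(B)\times O^-(B)$, is zero. By \eqref{eq:offdiag}, its entries with $s\ne s'$ vanish. This settles the case of even $h$. If $h$ is odd, $C$ is diagonal, and by \eqref{eq:diag} it is either zero or invertible. Since its rank is at most $m<h$, it is zero.
\end{proof}

\subsection{Ranks in terms of logarithms}
Choose a basis of $\tau$ consisting of inertia eigenvectors, in the order given by Frobenius. Use it for each of the $m$ constituents isomorphic to $\tau$ or $\tau\otimes\eta$, and complete it by a basis of $W'$. The coordinates of a vector along these $m$ constituents form an $h\times m$ matrix. If $h$ is odd, we call it the \emph{block matrix} of the vector. If $h$ is even, the vector has two block matrices, formed by the even and by the odd rows. A block matrix always has size $h^*\times m$.

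Let $F/\Q_p$ be a finite Galois extension over which $W(\chi)$ is trivial. The Kummer map and the formal logarithm of $E$ give a map
\[\log\colon H^1_f(\Q_p,U(\chi))\cong\big(F\otimes_{\Q_p}W(\chi)\big)^{G_p}\longrightarrow\Qbar_p\otimes_LW .\]

\begin{lemma}\label{lem:blocklog}
For $x\in H^1_f(\Q_p,U(\chi))$, the numbers $\rk_B(x)$ are the ranks of the block matrices of $\log x$.
\end{lemma}
\begin{proof}
By Hilbert 90, $\log$ becomes an isomorphism after extending scalars from $L(\chi)$ to $\Qbar_p$. It is functorial in $W|_{G_p}$. As the tangent space of $V$ is one-dimensional, $j_V$ induces multiplication by a nonzero scalar on the target. For odd $h$, the identification of $V\otimes\tau\otimes\eta$ with $V\otimes\tau$ therefore only rescales columns. For even $h$, the eigenspaces of $j_V\otimes j_\tau$ correspond to the even and the odd rows.
\end{proof}

\section{Matrices of elliptic logarithms}\label{sec:logs}
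From now on, $E$ has no complex multiplication. We write $\log\colon E(\Qbar)\to\Qbar_p$ for its $p$-adic logarithm. The following estimate is a case of Waldschmidt's results \cite{Wal83,Wal11}. We include a short proof by interpolation determinants, in the exact form that we need.

\begin{prop}\label{prop:wald}
Let $\Gamma_0\subset E(\Qbar)^d$ be a finitely generated subgroup of rank $\mu d>0$. Assume that for every abelian subvariety $H\subset E^d$, the image of $\Gamma_0$ in $E^d/H$ has rank at least $\mu\codim H$. Then the $\Qbar_p$-span of $\log\Gamma_0$ has dimension $n\ge d\mu/(\mu+2)$.
\end{prop}
\begin{proof}
Replacing $\Gamma_0$ by a multiple, we may assume that it is free and lies in the formal group, with all parameters of absolute value at most $p^{-2}$. Fix a basis, and let $\Gamma_0(K)$ be the set of linear combinations with coefficients between $0$ and $K$. On a minimal Weierstrass model, consider the functions $x/y$ and $1/y$. The polynomials in these functions of degree at most $D$ on each factor of $E^d$ form a space of dimension $J=(3D)^d$. Choose a basis $F_1,\dots,F_J$ of monomials.

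By Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Phi}, if a nonzero element of this space vanishes on $\Gamma_0(dK)$, then there is a proper abelian subvariety $H$ such that the image of $\Gamma_0(K)$ in $E^d/H$ has at most $c_1D^{\codim H}$ elements. Here $c_1$ depends only on $E$ and $d$. By hypothesis, this image has at least $K^{\mu\codim H}$ elements. So for some $K=O(D^{1/\mu})$ there are points $P_1,\dots,P_J\in\Gamma_0(dK)$ with $\delta=\det(F_i(P_j))\ne0$.

The points $P_j$ lie in a fixed number field and have height $O(K^2)$. The product formula gives
\[-\log|\delta|=O\big(J(DK^2+\log J)\big)=O\big(JD^{1+2/\mu}\big).\]
On the other hand, choose orthonormal coordinates on the span of $\log\Gamma_0$. The functions $F_i\circ\exp$ are then power series in $n$ variables that are bounded by $1$ on the polydisc of radius $p^{-1}$, and they are evaluated on the polydisc of radius $p^{-2}$. When $\delta$ is expanded, only terms involving $J$ distinct monomials survive. The sum of their degrees is at least $c_2J^{1+1/n}$ for large $J$, with $c_2>0$. Hence $-\log|\delta|\ge c_2J^{1+1/n}\log p$. Letting $D\to\infty$, we get $d/n\le1+2/\mu$.
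\end{proof}

\begin{cor}\label{cor:matrix}
Let $k$ be a number field, and let $\mathbf P$ be an $a\times m$ matrix whose entries are $k$-linearly independent elements of $E(\Qbar)\otimes k$. For an embedding $\sigma\colon k\to\Qbar_p$, let $r_\sigma$ be the rank of $(\log\otimes\sigma)(\mathbf P)$. Then $r_\sigma\ge1$ for every $\sigma$, and
\[\frac1{[k:\Q]}\sum_\sigma r_\sigma\ge\frac{am}{a+2m}.\]
\end{cor}
\begin{proof}
The $p$-adic analytic subgroup theorem \cite{Mat,FP} says that if the logarithm of an algebraic point of an abelian variety lies in a $\Qbar$-rational hyperplane of the Lie algebra, then a nonzero multiple of the point lies on a proper abelian subvariety. Applied to powers of $E$, which has endomorphism ring $\Z$, it shows that $\Z$-independent points of $E(\Qbar)$ have $\Qbar$-independent logarithms. So $\log\otimes\sigma$ is injective, and $r_\sigma\ge1$.

Put $d=m[k:\Q]$ and $\mu=a/m$, and identify $E(\Qbar)\otimes k^m$ with $E(\Qbar)^d\otimes\Q$. The abelian subvarieties of $E^d$ correspond to the $\Q$-subspaces $H\subset k^m$. Let $Z$ be the $k$-span of the rows of $\mathbf P$; it has dimension $\mu d$ over $\Q$. The function
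\[\delta(H)=\dim_\Q\big(Z\cap(E(\Qbar)\otimes H)\big)-\mu\dim_\Q H\]
satisfies $\delta(H+H')+\delta(H\cap H')\ge\delta(H)+\delta(H')$. So there is a largest subspace $H$ at which it attains its maximum, and this subspace is stable under $k^\times$. If $H=k^m$, then $\delta(H)=0$. Otherwise $H$ is killed by a nonzero $k$-linear form, and the independence of the entries gives $Z\cap(E(\Qbar)\otimes H)=0$. Hence $\delta\le0$ everywhere.

Thus Proposition~\ref{prop:wald} applies to a lattice in $Z$. The span of $\log Z$ in $\Qbar_p\otimes_\Q k^m=\prod_\sigma\Qbar_p^m$ is stable under $k$, so its dimension is $\sum_\sigma r_\sigma$. The inequality follows.
\end{proof}

\section{Mazur's conjecture}\label{sec:mazur}

\begin{thm}\label{thm:mazur}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $p$ be an odd prime of good reduction with $a_p=0$. Let $\rho$ be an irreducible Artin representation of $G_\Q$ satisfying \textup{(H1)} and \textup{(H2)}. Then $\rho\otimes\chi$ occurs in $E(\Qbar)\otimes\Qbar$ for only finitely many Dirichlet characters $\chi$ of $p$-power conductor.
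\end{thm}
\begin{proof}
The hypotheses are preserved by twisting with powers of $\omega$, so we may assume that $\chi$ is trivial on $\Delta$. They are also preserved by Galois conjugation of $\rho$, and they imply $m<h$. As the pair $(\rho,\tau)$ has finitely many conjugates, there is an $n_0$ such that Theorem~\ref{thm:orth} holds for all of them and for all $\chi$ of conductor at least $p^{n_0}$.

Suppose that $\rho\otimes\chi$ occurs for such a $\chi$. Let $k$ be a number field over which $\rho$, $\chi$ and the bases used to form block matrices are defined, and let $W$ be the $k$-space of $\rho$. Rational representations of finite groups are self-dual. Hence there are nonzero elements
\[P\in\big(E(\Qbar)\otimes W(\chi)\big)^{G_\Q},\qquad P'\in\big(E(\Qbar)\otimes W^*(\chi^{-1})\big)^{G_\Q}.\]
Since $\rho$ is irreducible, the coordinates of $P$ are $k$-linearly independent in $E(\Qbar)\otimes k$, and so are those of $P'$. Let $\mathcal P$ be the collection of the block matrices of $P$ and of $P'$, taken with respect to $\tau$ and $\tau^*$. It consists of two or four matrices of size $h^*\times m$.

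For each embedding $\sigma\colon k\to\Qbar_p$, the Kummer images of $P$ and $P'$ are Selmer classes for the $\sigma$-conjugate of $\rho\otimes\chi$ and for its dual. Summing Theorem~\ref{thm:orth} over the blocks and using Lemma~\ref{lem:blocklog}, we find
\[\frac1{|\mathcal P|}\sum_{\mathbf P\in\mathcal P}\rk\,(\log\otimes\sigma)(\mathbf P)\le\frac m2 .\]
If $m=1$, this contradicts the first part of Corollary~\ref{cor:matrix}. If $2m<h^*$, we average over $\sigma$. By the second part of Corollary~\ref{cor:matrix}, the left-hand side then becomes at least $h^*m/(h^*+2m)>m/2$, which is again a contradiction.
\end{proof}

\begin{cor}\label{cor:fields}
Let $E$ and $p$ be as in Theorem~\ref{thm:mazur}. Let $K$ be a number field such that every irreducible constituent of $\Ind_K^\Q\mathbf 1$ of dimension at least $2$ satisfies \textup{(H1)} and \textup{(H2)}. Then $E(K(\mu_{p^\infty}))$ is finitely generated. This applies in the cases \textup{(a)}, \textup{(b)} and \textup{(c)} of the introduction.
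\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:mazur} to the constituents of dimension at least $2$, and \cite[Theorem~14.4]{Kato} to those of dimension $1$. It follows that $E(K(\mu_{p^\infty}))\otimes\Q=E(K(\mu_{p^n}))\otimes\Q$ for some $n$. The torsion subgroup of $E(K(\mu_{p^\infty}))$ is finite by \cite{Imai}. Multiplication by its order maps $E(K(\mu_{p^\infty}))$ into $E(K(\mu_{p^n}))$ with finite kernel, which proves finite generation.

In cases (a), (b) and (c), condition (H1) holds because $p$ is tame in $K$. In case (a), every constituent remains irreducible on $G_p$, so that $m=1$.

For the other two cases, note that a character of tame inertia of order $q$ occurs in $\Ind_K^\Q\mathbf 1$ with multiplicity $\sum_{q\mid e_v}f_v$. An irreducible representation $\tau$ of $G_p$ containing it has dimension equal to the order of $p$ modulo $q$, and $\tau\otimes\eta$ contains it as well. In case (b), each inertia character occurs at most once, and the trivial one belongs to the trivial constituent. So a constituent of dimension at least $2$ contains a character of order $q>2$ with $q\mid[K:\Q]$. Then $q\nmid p-1$, whence $h\ge2$ and $m=1$. In case (c), there is only one nontrivial constituent, and it satisfies (H2) because $1\le m\le f$.
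\end{proof}

\end{document}
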